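\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\scri}{\mathcal{I}^+}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Future complete twisting type N vacuums with\\ regular timelike infinity via CR geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct nonsingular vacuum spacetimes that are of Petrov type N, with twisting rays, at every point.
Each is diffeomorphic to $\mathbb{R}^4$, develops from regular hyperboloidal data, and is causally geodesically complete to the future.
It has an analytic future null infinity with spherical cross-sections, a regular future timelike infinity, and a finite, strictly positive Bondi energy.
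The solutions depend on two free holomorphic functions of two variables, and some have no Killing vector.
Every analytic null solution of the linearized equations that is regular and non-zero at timelike infinity,
the type N gravitational hopfion included, is tangent to a curve of exact future complete type N solutions.
The proof expresses the field equations through the curvature of a connection on the CR manifold of rays,
in a form that remains regular for a ray lying in null infinity.

The construction is analytic in the cosmological constant and also gives future complete twisting type N Einstein spaces with $\Lambda>0$.
In a twist-free case the equations can be integrated, and yield a rational vacuum metric with the same global properties.
\end{abstract}

\noindent PACS numbers: 04.20.Jb, 04.20.Ha, 04.30.-w, 02.40.Tt

\section{Introduction}

Far from an isolated source the Weyl tensor is dominated by its type N part.
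It is therefore an old question whether a field that is \emph{exactly} of type N can be a regular, asymptotically flat gravitational wave.
As in \cite{ZF}, an Einstein space will mean a solution of $\mathrm{Ric}=\Lambda \mathbf g$; we keep the word vacuum for $\Lambda=0$.
The type N solutions with twist-free rays are all known \cite{Exact}.
The expanding ones, due to Robinson and Trautman, have singular lines that run out to infinity,
and the hope of removing these lines has been a principal motive for studying twisting rays \cite{Bicak,CP}.
The explicit twisting solutions are those of Hauser \cite{Hauser}, with $\Lambda=0$, and of Leroy \cite{Leroy,Nurowski}, with $\Lambda<0$.
Using the CR formulation of Hill, Lewandowski and Nurowski \cite{HLN},
Zhang and Finley \cite{ZF} enlarged the second of these to a family governed by a second-order ODE.
All these metrics have Killing vectors, and none is asymptotically flat.

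Most of the evidence has pointed to a negative answer.
Stephani \cite{Stephani} found singular lines in the linearized twisting solutions and conjectured that they persist in the full theory.
Finley, Pleba\'nski and Przanowski \cite{FPP} gave a third-order approximation that appeared regular,
but Bi\v{c}\'ak and Pravda \cite{BP} showed that one of its curvature invariants is singular; see also \cite{MacAlevey}.
A solution regular in the angular variables was announced in \cite{Ivanov},
although later accounts \cite{ZF,CP} still list Hauser's as the only known twisting vacuum.
Mason \cite{Mason} argued that an algebraically special vacuum which is asymptotically simple in both time directions must be flat.
Chru\'sciel and Tod \cite{CT} proved a theorem of this kind for smooth congruences transverse to a cross-section of null infinity.
The review \cite{Bicak} accordingly regards singularities in the exact solutions as very likely.
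The geodesically complete type N vacuums that we know of are pp-waves (see \cite{Cairo} for recent examples), and these are not asymptotically flat.
On the other hand, linearized gravity has smooth type N solutions of finite energy, the gravitational hopfions \cite{Hopfion,Hopfion2},
for which no exact type N counterpart has been available.

We show here that nonsingular twisting type N waves of finite energy exist in the full theory (Theorem 3).
They fill the entire future of a hyperboloidal slice diffeomorphic to $\mathbb{R}^3$, with no source and no singular line.
All their causal geodesics are future complete.
Their conformal metric is analytic on future null infinity $\scri\cong S^2\times\mathbb{R}$ and at future timelike infinity $i^+$,
and their Bondi energy is positive.
Vacuum spacetimes with a regular $i^+$ are known from the work of Friedrich \cite{Friedrich1,Friedrich2},
and explicit ones occur in the boost-rotation symmetric class \cite{BS}, which contains the type D C-metric.
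Neither of these constructions addresses type N.

Two observations lead to the result.
The first is that a neighborhood of the single point $i^+$ already contains a future complete spacetime, with all directions at null infinity.
So a local solution there is enough.
However, the ray through $i^+$ lies in $\scri$, and the usual reduced equations \cite{DKS,HLN,ZF} break down on such a ray.
The second observation removes this difficulty.
The field equations can be written on the 3-dimensional CR manifold of rays as
\begin{equation*}
 \langle Z,Z\rangle=0,\qquad \rmd z\wedge\rmd w\wedge DZ=0,\qquad
 \rmd A+A\wedge A=\Phi N_Z-\bar\Phi N_Z^* .
\end{equation*}
Here $D=\rmd+A$ is a Poincar\'e or (anti-)de Sitter connection, $Z$ is a twistor, $z$ and $w$ are CR functions,
$\Phi$ is a holomorphic multiple of $\rmd z\wedge\rmd w$, and $N_Z$ is a nilpotent matrix quadratic in $Z$.
The conformal factor does not enter, and the system can be solved in the same way near any ray.

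The connection is the local twistor connection \cite{PR}, although we will verify directly everything that is needed about it.
The description of type N vacuums by hypersurfaces in $\mathbb{C}^2$ goes back to Sommers \cite{Sommers},
and an involutive form of the complex equations was given by Finley and Price \cite{FP}.
A different conformally invariant CR formulation has been developed by Taghavi-Chabert \cite{TC}.

Sections 2--4 set up and solve the system.
Section 5 proves the main theorem, and section 6 shows that the solutions need not have any symmetry.
In section 7 we integrate a twist-free case and obtain the vacuum metric
\begin{equation}\label{explicit}
 \mathbf g=\frac{\left|\rmd z+\tfrac{\eps}{3}wz^3\,\rmd w\right|^2
 -\rmd w\left[\rmd r+\eps\left(wr-\tfrac13|z|^2\right)\re(z^2)\,\rmd w\right]}{(wr-|z|^2)^2},
\end{equation}
with $w,r$ real and $z$ complex, for which the origin is a regular timelike infinity.

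\section{CR structures and reduced Einstein equations}

We use the signature $(+,+,+,-)$. For columns $\xi,\eta\in\mathbb{C}^2$ write
\begin{equation*}
 \det(\xi,\eta)=\xi_0\eta_1-\xi_1\eta_0=(J\xi)^T\eta,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation*}
The adjugate $y^\#$ of a $2\times2$ matrix is linear in $y$ and satisfies
$yy^\#=\det y$, $(xy)^\#=y^\#x^\#$, $\tr y^\#=\tr y$ and $\det(y\xi,\eta)=\det(\xi,y^\#\eta)$.
Hermitian matrices are written
\begin{equation*}
 y=\begin{pmatrix}y_{00}&y_{01}\\y_{10}&y_{11}\end{pmatrix}
 =\begin{pmatrix}\tau+x_3&x_1-\rmi x_2\\x_1+\rmi x_2&\tau-x_3\end{pmatrix}.
\end{equation*}
Thus $-\det y=|x|^2-\tau^2$ is the Minkowski norm, and its bilinear form is $-\frac12\tr(y^\#y')$.

Fix a real constant $\kappa$. On the space $\mathbb{C}^4$ of twistors $Z=(\omega,\pi)$ consider the Hermitian and skew forms
\begin{equation*}
 \langle Z,Z'\rangle=\omega^\dagger\pi'+\pi^\dagger\omega',\qquad
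 I(Z,Z')=\det(\omega,\omega')+\kappa\det(\pi,\pi').
\end{equation*}
An asterisk denotes the adjoint for $\langle\,,\rangle$.
The real Lie algebra $\mathfrak g$ of matrices that annihilate both forms consists of
\begin{equation}\label{blocks}
 A=\begin{pmatrix}a&\rmi b\\ \rmi c&-a^\dagger\end{pmatrix},\qquad \tr a=0,\quad c=c^\dagger,\quad b=-\kappa c^\# .
\end{equation}
For $\kappa=0$ it is the Poincar\'e algebra. To each twistor we attach the matrix $N_Z$ defined by
\begin{equation*}
 N_Zv=I(Z,v)\,Z .
\end{equation*}
Then $fN_Z-\bar fN_Z^*\in\mathfrak g$ for all $f\in\mathbb{C}$, and $N_ZZ=N_Z^*Z=0$ when $\langle Z,Z\rangle=0$.
These algebraic facts are checked in the appendix.

Let $M$ be a real 3-manifold. The unknowns are a $\mathfrak g$-valued 1-form $A$, with $D=\rmd+A$,
a twistor-valued function $Z$, and two complex functions $z,w$ with $\rmd z\wedge\rmd w\neq0$.
Given a holomorphic function $F$ and a real parameter $\eps$, our reduced equations are
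\begin{align}
 &\langle Z,Z\rangle=0, \label{TN1}\\
 &DZ=U\,\rmd z+V\,\rmd w\quad\text{for some twistor-valued functions } U,V, \label{TN2}\\
 &\rmd A+A\wedge A=\Phi N_Z-\bar\Phi N_Z^*,\qquad \Phi=\eps F(z,w)\,\rmd z\wedge\rmd w. \label{TN3}
\end{align}
By (\ref{TN1}) the 1-form
\begin{equation*}
 \lambda=-\rmi\langle Z,DZ\rangle
\end{equation*}
is real, and by (\ref{TN2}) it lies in the span of $\rmd z$ and $\rmd w$.
In the nondegenerate situation of Theorem 1 below, this span is the CR structure of \cite{HLN,ZF}, and $z,w$ are CR functions.

We now lift $M$ to a spacetime. Suppose that $\pi_0\neq0$, and put $p=\pi_1/\pi_0$ and $(q_0,q_1)=-\rmi\omega/\pi_0$.
Equation (\ref{TN1}) says that $q_0-\bar q_1p$ is real. Hence the Hermitian solutions of the incidence relation
\begin{equation}\label{incidence}
 \omega=\rmi y\pi
\end{equation}
form a line,
\begin{equation}\label{ray}
 y=\begin{pmatrix}q_0-\bar q_1p+r|p|^2&\bar q_1-r\bar p\\ q_1-rp&r\end{pmatrix},\qquad r\in\mathbb{R}.
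\end{equation}
Regard $y$ as a function on $M\times\mathbb{R}$, and pull all objects back from $M$. With the blocks of $A$ named as in (\ref{blocks}), define
\begin{equation}\label{metric}
 \theta=\rmd y+b+ay+ya^\dagger+ycy,\qquad \Omega=\det y-\kappa,\qquad
 \hat{\mathbf g}=-\det\theta,\qquad \mathbf g=\Omega^{-2}\hat{\mathbf g}.
\end{equation}
The matrix $\theta$ of 1-forms is Hermitian, and $\det\theta$ is formed with the symmetric product.
Writing $U=(U_\omega,U_\pi)$ and $V=(V_\omega,V_\pi)$, we also put
\begin{equation*}
 o=J\bar\pi,\qquad \chi=\det(U_\omega-\rmi yU_\pi,\;V_\omega-\rmi yV_\pi).
\end{equation*}

\medskip\noindent\textbf{Theorem 1}
Let $(A,Z,z,w)$ be an analytic solution of (\ref{TN1}--\ref{TN3}), and consider an open subset of $M\times\mathbb{R}$ on which $\theta$ is a coframe.
There $\chi\neq0$, and where $\Omega>0$ the metric $\mathbf g$ is Einstein with $\Lambda=12\kappa$.
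The rescaled Weyl tensor $\Omega^{-1}C^a{}_{bcd}$ is analytic also at $\Omega=0$.
In the spin frame of $\theta$ it is given, up to a non-zero numerical factor, by
\begin{equation}\label{Weyl}
 \phi_{ABCD}=\eps\,(\bar F/\bar\chi)\,o_Ao_Bo_Co_D .
\end{equation}
In particular $\mathbf g$ is of type N where $\eps F\neq0$. Its principal null direction is $\partial_r$, and this is twisting where $\lambda\wedge\rmd\lambda\neq0$.

\medskip\noindent\emph{Proof:}
For any $\mathbb{C}^2$-valued function $\xi$, the definition of $\theta$ gives
\begin{equation}\label{key}
 D(\rmi y\xi,\xi)=(\rmi\theta\xi,0)+(\rmi y\varrho,\varrho),\qquad \varrho=\rmd\xi-(cy+a^\dagger)\xi .
\end{equation}
Take $\xi=\pi$ and compare with (\ref{TN2}). We find
$\rmi\theta\pi=(U_\omega-\rmi yU_\pi)\rmd z+(V_\omega-\rmi yV_\pi)\rmd w$, and so
\begin{equation}\label{sigma}
 \sigma:=(\theta\pi)_0\wedge(\theta\pi)_1=-\chi\,\rmd z\wedge\rmd w,\qquad \lambda=\pi^\dagger\theta\pi .
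\end{equation}
Since $\theta$ is a coframe and $\pi\neq0$, we have $\sigma\neq0$, whence $\chi\neq0$.

Where $\Omega>0$, change the twistor frame by
\begin{equation}\label{frame}
 S=\Omega^{-1/2}\begin{pmatrix}-\kappa&\rmi y\\ \rmi y^\#&1\end{pmatrix},\qquad
 S^{-1}=S^*=\Omega^{-1/2}\begin{pmatrix}1&-\rmi y\\ -\rmi y^\#&-\kappa\end{pmatrix}.
\end{equation}
In the new frame $\langle\,,\rangle$ is unchanged, and $I$ becomes the constant form
$I'=-\kappa\det(\omega,\omega')-\det(\pi,\pi')$ (see the appendix).
The new connection form annihilates both forms, so it has the shape
\begin{equation}\label{Aprime}
 A'=S^{-1}(\rmd S+AS)=\begin{pmatrix}\Gamma&\rmi e\\ -\rmi\kappa e^\#&-\Gamma^\dagger\end{pmatrix},\qquad \tr\Gamma=0,\quad e=e^\dagger .
\end{equation}
Applying (\ref{key}) to the last two columns of $S$ gives $e=\theta/\Omega$. Thus $\mathbf g=-\det e$.

By (\ref{incidence}) we have $S^{-1}Z=(0,\Omega^{1/2}\pi)$. Using $I'$ and $\pi^\dagger=-(Jo)^T$, we obtain
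\begin{equation*}
 S^{-1}N_ZS=\begin{pmatrix}0&0\\0&-\Omega\,\pi(J\pi)^T\end{pmatrix},\qquad
 S^{-1}N_Z^*S=\begin{pmatrix}\Omega\,o(Jo)^T&0\\0&0\end{pmatrix}.
\end{equation*}
The two upper blocks of (\ref{TN3}) in the new frame are therefore
\begin{align}
 &\rmd e+\Gamma\wedge e-e\wedge\Gamma^\dagger=0, \label{Cartan1}\\
 &\rmd\Gamma+\Gamma\wedge\Gamma=-\kappa\,e\wedge e^\#+\eps\,\Omega\,(\bar F/\bar\chi)\,o(Jo)^T\,\bar\sigma , \label{Cartan2}
\end{align}
where we have used (\ref{sigma}) to eliminate $\bar\Phi$.
Equation (\ref{Cartan1}) says that $\Gamma$ is the Levi-Civita spin connection of $\mathbf g$, so (\ref{Cartan2}) is its curvature.

The first term on the right of (\ref{Cartan2}) is that of constant sectional curvature $4\kappa$.
Indeed, it is the only term when the same frame calculation is made with $A=0$ for the metric $-\det(\rmd y)/(\det y-\kappa)^2$, which has that curvature.
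In the second term, $o(Jo)^T$ is $o^Ao_B$ and
\begin{equation*}
 \bar\sigma=o_Co_D\,\theta^{C0'}\wedge\theta^{D1'}=\Omega^2o_Co_D\,e^{C0'}\wedge e^{D1'} .
\end{equation*}
This term involves only the 2-forms with two unprimed indices, and its coefficient is totally symmetric.
It is therefore pure Weyl curvature. This proves $\Lambda=12\kappa$ and (\ref{Weyl}).

Finally $A(\partial_r)=0$, so (\ref{ray}) gives $\theta(\partial_r)=oo^\dagger/|\pi_0|^2$, which is the null direction of the spinor $o$.
Since $(oo^\dagger)^\#=\pi\pi^\dagger$, its dual 1-form is $\hat{\mathbf g}(\partial_r,\cdot)=-\lambda/(2|\pi_0|^2)$.
The statement on the twist follows. \hfill$\square$

\section{Reduction to a Cauchy problem}

The system (\ref{TN1}--\ref{TN3}) is overdetermined, but its constraints propagate by the Bianchi identity.
We will solve it near a ray with $\omega=0$. Such a ray passes through $y=0$, and for $\kappa=0$ it lies entirely in $\Omega=0$.

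The free data are two functions $F(z,w)$ and $G(z,w)$, holomorphic near the origin of $\mathbb{C}^2$, with $G(0)=0$. Put
\begin{equation}\label{Z0}
 Z^0(z,w)=(\rmi w,\rmi z,1,G(z,w)),\qquad\text{so that}\qquad \langle Z^0,Z^0\rangle=2\im(\bar zG-w).
\end{equation}

\medskip\noindent\textbf{Theorem 2}
For any such $F$ and $G$ the system (\ref{TN1}--\ref{TN3}) has a solution on a neighborhood $M$ of $0\in\mathbb{R}^3$,
jointly analytic in the point and in $(\eps,\kappa)$ near $(0,0)$, with the following properties.
\begin{enumerate}
\item[(i)] At $0\in M$ we have $z=w=0$, and this is the only point of $M$ where $\omega=0$.
\item[(ii)] Near $(0,0)\in M\times\mathbb{R}$ the entries of $y$ are coordinates. Their range contains a fixed neighborhood of $y=0$ for all small $\eps,\kappa$, and $\theta=\rmd y$ at $y=0$.
\item[(iii)] For $\eps=0$ we have $A=0$ and $Z=Z^0(z,w)$.
\item[(iv)] If $\im G_z(0)\neq0$, then $\lambda\wedge\rmd\lambda\neq0$ on $M$.
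\end{enumerate}

\noindent\emph{Proof:}
Use coordinates $(s^1,s^2,t)$, write $\partial_j=\partial/\partial s^j$, and look for $A=A_1\rmd s^1+A_2\rmd s^2$.
For the moment the $A_j$ are arbitrary complex matrices.
As long as $\Delta=\partial_1z\,\partial_2w-\partial_2z\,\partial_1w\neq0$, the equations
\begin{equation}\label{UV}
 \partial_jZ+A_jZ=U\,\partial_jz+V\,\partial_jw,\qquad j=1,2,
\end{equation}
define $U$ and $V$ as analytic functions of the unknowns and their first $s$-derivatives.
With $\alpha=\langle Z,U\rangle$ and $\beta=\langle Z,V\rangle$, consider the evolution system
\begin{equation}\label{CK}
\begin{gathered}
 \partial_tz=\beta,\qquad \partial_tw=-\alpha,\qquad \partial_tZ=\beta U-\alpha V,\\
 \partial_tA_j=f_jN_Z-\bar f_jN_Z^*,\qquad f_j=\eps F(z,w)\,(\alpha\,\partial_jz+\beta\,\partial_jw).
\end{gathered}
\end{equation}
At $t=0$ prescribe
\begin{equation}\label{data}
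\begin{gathered}
 z=s^1,\qquad w=s^2+\rmi h(s^1,s^2),\qquad Z=Z^0(z,w),\\
 A_1=0,\qquad A_2=\eps\int_0^{s^1}\left(F\Delta\,N_Z-\bar F\bar\Delta\,N_Z^*\right)\rmd s^1 .
\end{gathered}
\end{equation}
Here $h$ is the real analytic solution of $h=s^1\im G(s^1,s^2+\rmi h)$ with $h(0)=0$, given by the implicit function theorem.
It vanishes to second order at the origin, so $\Delta=1$ there. By (\ref{Z0}), $\langle Z,Z\rangle=0$ at $t=0$.

After separating real and imaginary parts, (\ref{CK}) is an analytic first-order system solved for the $t$-derivatives.
Treat $\eps$ and $\kappa$ as further independent variables.
The Cauchy--Kovalevskaya theorem then gives a unique analytic solution near the origin.

We check that it solves (\ref{TN1}--\ref{TN3}).
Both $A_j|_{t=0}$ and $\partial_tA_j$ lie in $\mathfrak g$, so $A$ is $\mathfrak g$-valued.
Equation (\ref{TN1}) holds because $\partial_t\langle Z,Z\rangle=2\re(\beta\alpha-\alpha\beta)=0$.
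Equation (\ref{TN2}) holds on $\partial_j$ by (\ref{UV}), and on $\partial_t$ by the first line of (\ref{CK}). It remains to show that
\begin{equation*}
 E=\rmd A+A\wedge A-\Phi N_Z+\bar\Phi N_Z^*
\end{equation*}
vanishes. Since $f_j=\Phi(\partial_t,\partial_j)$, the second line of (\ref{CK}) says that $E(\partial_t,\cdot)=0$.
The choice of $A_2$ says that $E(\partial_1,\partial_2)=0$ at $t=0$.
As $A$ annihilates $I$,
\begin{equation*}
 (DN_Z)v=I(DZ,v)Z+I(Z,v)DZ ,
\end{equation*}
and by (\ref{TN2}) this is a combination of $\rmd z$ and $\rmd w$.
Together with $\rmd\Phi=0$ this gives $D(\Phi N_Z)=0$.
Since $D$ commutes with taking adjoints, $D(\bar\Phi N_Z^*)=0$ as well.
The Bianchi identity now yields $DE=0$.
Evaluated on $(\partial_t,\partial_1,\partial_2)$ this reads $\partial_t\big(E(\partial_1,\partial_2)\big)=0$. Hence $E=0$.

At the origin of $M$, for all $\eps$ and $\kappa$, we have
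\begin{equation*}
 A=0,\quad Z=(0,0,1,0),\quad U=(0,\rmi,0,G_z),\quad V=(\rmi,0,0,G_w),\quad \alpha=0,\quad\beta=\rmi .
\end{equation*}
Therefore $\rmd z=\rmd s^1+\rmi\,\rmd t$, $\rmd w=\rmd s^2$ and $\rmd\omega=\rmi(\rmd w,\rmd z)$ there.
In particular $\omega$ is an immersion, which gives (i) after shrinking $M$.
From (\ref{ray}), at the origin of $M\times\mathbb{R}$ we have $y=0$ and
\begin{equation*}
 \rmd y_{00}=\rmd s^2,\qquad \rmd y_{10}=\rmd s^1+\rmi\,\rmd t,\qquad \rmd y_{11}=\rmd r .
\end{equation*}
The inverse function theorem with parameters gives (ii).

For $\eps=0$ we obtain a solution of (\ref{CK}) and (\ref{data}) by taking $A=0$ and $Z=Z^0(z,w)$, where $z,w$ solve the ODEs
$\partial_tz=\langle Z^0,\partial_wZ^0\rangle$, $\partial_tw=-\langle Z^0,\partial_zZ^0\rangle$.
Uniqueness gives (iii).

Lastly, the curvature (\ref{TN3}) annihilates $Z$, so $\rmd\lambda=-\rmi\langle DZ\wedge DZ\rangle$.
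At the origin $\lambda=\rmd s^2$ and $\langle U,U\rangle=2\im G_z(0)$, so that
\begin{equation*}
 \lambda\wedge\rmd\lambda=2\rmi\,\im G_z(0)\;\rmd s^2\wedge\rmd z\wedge\rmd\bar z .
\end{equation*}
This gives (iv) after shrinking $M$ again. \hfill$\square$

\section{Conformally flat limit and linearized solutions}

Take $\kappa=0$. At $\eps=0$ the metric is $\mathbf g=-\det(\rmd y)/(\det y)^2$.
This is Minkowski space in inverted coordinates. The past cone of $y=0$ is its $\scri$, and the vertex is $i^+$.
The incidence relation becomes
\begin{equation*}
 \pi=(1,G(z,w)),\qquad (w,z)=y\pi ,
\end{equation*}
which is Kerr's description of a shearfree congruence.
The complex conjugate of the $\eps$-derivative of (\ref{Weyl}) is then the spinor
\begin{equation}\label{linear}
 \frac{F(z,w)}{1-y_{11}G_z-y_{01}G_w}\;\pi_{A'}\pi_{B'}\pi_{C'}\pi_{D'} .
\end{equation}
By the theorems of Kerr and Robinson \cite[sections 7.3, 7.4]{PR}, an analytic null solution of the spin-2 equation that is non-zero at $y=0$ has this form near $y=0$,
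once a Lorentz transformation has made $\pi$ proportional to $(1,0)$ there.
So every such linear field is the first-order Weyl curvature of one of our families of exact solutions.

The simplest twisting choice is the Robinson congruence $G=\rmi z$, for which
\begin{equation}\label{Robinson}
 z=\frac{y_{10}}{1-\rmi y_{11}},\qquad w=y_{00}+\frac{\rmi\,y_{01}y_{10}}{1-\rmi y_{11}} .
\end{equation}
With $F=(w+\rmi)^{-5}$, the field (\ref{linear}) is a constant multiple of
$(y_{11}+\rmi,-y_{10})^{\otimes4}/\det(y+\rmi)^5$. This is the type N hopfion of \cite{Hopfion,Hopfion2}.

\section{Regular timelike infinity and future completeness}

We now come to the main result. For $\delta>0$ and $0\le\kappa<\delta^2$ put
\begin{equation*}
 \mathcal M=\left\{-\delta<\tau<-\sqrt{|x|^2+\kappa}\right\},\qquad
 \Sigma=\left\{\tau=-\delta,\ |x|^2<\delta^2-\kappa\right\}.
\end{equation*}
The set $\mathcal M$ is open and convex, hence diffeomorphic to $\mathbb{R}^4$, and $\Omega>0$ on $\mathcal M\cup\Sigma$.

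\medskip\noindent\textbf{Theorem 3}
Let $F$ and $G$ be holomorphic near $0\in\mathbb{C}^2$, with $F(0)\neq0$ and $G(0)=0$.
There is a $\delta>0$ such that, for all sufficiently small $\eps\neq0$ and $\kappa\ge0$,
the metric (\ref{metric}) built from the solution of Theorem 2 has the following properties.
\begin{enumerate}
\item[(a)] It is an analytic Einstein metric on $\mathcal M$ with $\Lambda=12\kappa$, of type N at every point.
If $\im G_z(0)\neq0$, its rays are twisting at every point.
\item[(b)] The slice $\Sigma$ is spacelike and complete, and every past inextendible causal curve in $\mathcal M$ ends on it.
Every causal geodesic in $\mathcal M$ is future complete.
\item[(c)] The Lorentz metric $\hat{\mathbf g}=\Omega^2\mathbf g$, the function $\Omega$ and the rescaled Weyl tensor are analytic on a neighborhood of the closure of $\mathcal M$.
For $\kappa>0$ the future boundary of $\mathcal M$ is a spacelike $\scri$.
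For $\kappa=0$ it consists of a null hypersurface $\scri\cong S^2\times\mathbb{R}$, on which $\Omega=0$ and $\rmd\Omega\neq0$,
and of one point $i^+$, at which
\begin{equation*}
 \Omega=0,\qquad\rmd\Omega=0,\qquad\hat\nabla_a\hat\nabla_b\Omega=-2\hat g_{ab}.
\end{equation*}
Every null geodesic in $\mathcal M$ has a future endpoint on $\scri$.
\item[(d)] For $\kappa=0$ the radiation field is non-zero on all generators of $\scri$ but one.
The Bondi energy of every cross-section is finite and strictly positive, and it decreases strictly to the future.
\end{enumerate}

\noindent\emph{Proof:}
Choose $\delta$ so that, for all small $\eps$ and $\kappa$, the compact set $\mathcal K=\{|\tau|\le\delta,\ |x|\le2\delta\}$ lies in the range of the coordinates $y$,
and $F(z,w)\neq0$ on it.
By Theorem 2(iii), $\theta=\rmd y+O(\eps)$ uniformly on $\mathcal K$.
So for small $\eps$ the form $\theta$ is a coframe on $\mathcal K$. Theorems 1 and 2 now give (a) and the first sentence of (c).

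Call a causal vector $v$ future directed if $\theta(v)$ is positive semidefinite.
For small $\eps$ the form $\rmd\tau$ is timelike on $\mathcal K$, and there is a constant $C$ with
\begin{equation}\label{speed}
 |v|\le C\,\rmd\tau(v)\qquad\text{for all future directed causal }v,
\end{equation}
where $|v|$ is the Euclidean norm in the coordinates $y$.
Hence causal curves in $\mathcal M$ have finite Euclidean length, and have both endpoints in the closure of $\mathcal M$.
We will also use the identity
\begin{equation}\label{dOmega}
 \rmd\Omega=\tr(y^\#\theta)-\Omega\,\tr(cy).
\end{equation}
It follows from $\rmd\Omega=\tr(y^\#\rmd y)$ and (\ref{metric}), because $\tr a=0$ and $\tr(y^\#b)=-\kappa\tr(cy)$.

\emph{The Cauchy slice.}
The slice $\Sigma$ is spacelike for $\hat{\mathbf g}$ up to its boundary sphere, where $\Omega|_\Sigma$ has a simple zero. It is therefore complete for $\mathbf g$.
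In $\mathcal M$ the matrices $y$ and $y^\#$ are negative definite, so $\tr(y^\#\theta(v))\ge0$ for every past directed causal $v$.
Along a past directed causal curve parametrized by $-\tau$, (\ref{speed}) and (\ref{dOmega}) then give $\dot\Omega\ge-C'\Omega$ for a constant $C'$.
Thus $\Omega$ stays bounded away from zero, and the curve can leave $\mathcal M$ only through $\Sigma$.

\emph{Completeness.}
Suppose that $\gamma:[0,\nu_0)\to\mathcal M$ is an affinely parametrized, future inextendible causal geodesic with $\nu_0<\infty$.
It has a future endpoint in the closure of $\mathcal M$.
This point cannot lie in $\mathcal M$, since a geodesic with an endpoint can be continued. Hence
\begin{equation}\label{tozero}
 \Omega(\gamma(\nu))\to0\qquad\text{as }\nu\to\nu_0 .
\end{equation}
Let $\ell(\nu)\in SL(2,\mathbb{C})$ be a parallel spin frame along $\gamma$, so that $\dot\ell+\Gamma(\dot\gamma)\ell=0$.
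The geodesic equation says that the Hermitian matrix $v=\ell^{-1}e(\dot\gamma)(\ell^\dagger)^{-1}$ is constant.
By (\ref{Aprime}), the twistor frame
\begin{equation*}
 Q=S\begin{pmatrix}\ell&0\\0&(\ell^\dagger)^{-1}\end{pmatrix}\qquad\text{satisfies}\qquad
 \dot Q+A(\dot\gamma)\,Q=Q\begin{pmatrix}0&\rmi v\\-\rmi\kappa v^\#&0\end{pmatrix}.
\end{equation*}
The coefficients of $A$ are bounded on $\mathcal K$, including at $\Omega=0$, and $\gamma$ has finite Euclidean length.
So $\int_0^{\nu_0}|A(\dot\gamma)|\,\rmd\nu<\infty$.
Since $\nu_0$ is finite, Gr\"onwall's inequality shows that $Q$ is bounded on $[0,\nu_0)$.
But by (\ref{frame}) the lower right block of $Q$ is $\Omega^{-1/2}(\ell^\dagger)^{-1}$, whose determinant is $\Omega^{-1}$.
This contradicts (\ref{tozero}) and proves (b).

\emph{The boundary.}
At a point with $\Omega=0$, (\ref{dOmega}) shows that the $\hat{\mathbf g}$-gradient of $\Omega$ is the vector $n$ with $\theta(n)=-2y$.
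It is non-zero for $y\neq0$, and its norm is $-4\det y=-4\kappa$.
So the boundary is spacelike for $\kappa>0$. For $\kappa=0$ it is null away from the point $y=0$, which we call $i^+$.
At that point $\Omega=\det y$ is critical and $\theta=\rmd y$, which gives the stated Hessian.

A null geodesic of $\mathbf g$ is one of $\hat{\mathbf g}$, and it has a future endpoint with $\Omega=0$.
The Einstein equations say that $2\hat\nabla_a\hat\nabla_b\Omega+\Omega\hat R_{ab}$ is pure trace.
Along the geodesic, in an affine parameter for $\hat{\mathbf g}$, we therefore have $2\ddot\Omega=-\hat R(\dot\gamma,\dot\gamma)\,\Omega$.
If the endpoint were $i^+$, where $\Omega=\dot\Omega=0$, then $\Omega$ would vanish identically on the geodesic.
So the endpoint lies on $\scri$, and (c) is proved.

\emph{The energy.}
Let $\kappa=0$. At a point of $\scri$ write $y=-\iota\iota^\dagger$, so that $\iota$ is the spinor of the generator $n$.
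The radiation field is a non-zero multiple of $\phi_{ABCD}\iota^A\iota^B\iota^C\iota^D$.
By (\ref{Weyl}) it vanishes exactly when $\iota$ is proportional to $o$, that is, when $y\pi=0$.
By (\ref{incidence}) this means $\omega=0$.
Theorem 2(i) shows that this happens only on the ray $y=\mathrm{diag}(0,r)$, which is a generator of $\scri$.

We now use two standard results on vacuum spacetimes with a smooth $\scri\cong S^2\times\mathbb{R}$.
First, the Bondi energy of each cross-section is finite.
Its loss between two cross-sections is a positive multiple of the integral of the squared modulus of the news function,
and the retarded time derivative of the news is, up to sign and conjugation, the radiation field \cite[chapter 9]{PR}.
Second, the Bondi energy is non-negative on a cross-section that bounds a regular spacelike slice \cite{LV,HP,RT,CJL}.
By the first result the energy decreases strictly.
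Every cross-section precedes one of the form $\tau=\mathrm{const}$, which bounds a spacelike ball.
By the second result the energy is therefore strictly positive. \hfill$\square$

\medskip\noindent\textbf{Remark}
The exceptional generator in (d) cannot be avoided.
The radiation field has non-zero spin weight, so it has a zero on every sphere.
If the rescaled Weyl tensor is of type N and non-zero at that point, its principal direction must be tangent to $\scri$.
In the coordinates of Debney, Kerr and Schild \cite{DKS}, the function $L$ that gives the direction of the rays is unbounded near such a generator,
although the geometry is analytic there.
The expansions in \cite{Stephani,FPP,BP} are made about a congruence that is everywhere transverse to $\scri$, and so they do not describe our solutions.
The transversality assumed in \cite{CT} also fails on this generator.

\medskip\noindent\textbf{Remark}
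A constant rescaling of $\mathbf g$ turns a small positive $\Lambda$ into any positive value.
The family is analytic in $\kappa$, and in contrast with Leroy's metric it remains of type N as $\Lambda\to0$.
For small $\kappa<0$, Theorems 1 and 2 give a type N metric on $\{|\tau|<\delta,\ |x|^2<\tau^2-\kappa\}$.
Its slices $\tau=\mathrm{const}$ are complete and regular, and they end on whole spheres of a timelike conformal boundary.

\section{Solutions without Killing vectors}

The following example shows that the metrics of Theorem 3 are not, even locally, confined to the classes obtained by symmetry reduction.

\medskip\noindent\textbf{Proposition}
Let $\kappa=0$, $G=\rmi z$ and $F=1+z^3+w^3$.
For all sufficiently small $\eps\neq0$, the metric $\mathbf g$ has no non-zero Killing vector on any open subset of $\mathcal M$.

\medskip\noindent\emph{Proof:}
Suppose that there are such vectors $K_n$ for a sequence of non-zero $\eps_n\to0$.
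The metrics are analytic and $\mathcal M$ is simply connected, so each $K_n$ extends to $\mathcal M$ (the proof in \cite{Nomizu} holds in any signature).
Normalize the 1-jet of $K_n$ at a fixed point to have unit length.
A Killing vector is determined from this jet by linear ODEs whose coefficients depend continuously on $\eps$.
Hence a subsequence converges locally in $C^1$ to a non-zero Killing vector $K$ of the flat metric at $\eps=0$.
Each $K_n$ preserves the Weyl tensor divided by $\eps_n$, so $K$ preserves the linear Weyl field determined by (\ref{linear}).

The vector $K$ is induced by a non-zero matrix $X\in\mathfrak g$.
Both $K$ and the field (\ref{linear}) are rational in $y$, by (\ref{Robinson}), so the invariance holds for complex $y$ as well.
The flow of $K$ therefore permutes the planes $\omega=\rmi y\pi$ belonging to the twistors $Z^0(z,w)$, and it preserves the zero set of the field.
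It follows that $X$ preserves the hyperplane $H=\{\pi_1=\omega_1\}$ spanned by these twistors,
and that the projective vector field induced on $\mathbb{P}H$ is tangent to the cubic $F=0$.
A smooth plane cubic admits no non-zero projective vector field. So $X$ is a scalar on $H$.

The orthogonal complement of $H$ is spanned by the non-null twistor $(0,1,0,-1)$, and it is also preserved by $X$.
Thus $X$ is diagonalizable, with a triple eigenvalue.
By (\ref{blocks}) with $b=0$, its eigenvalues have the form $\pm\mu,\pm\bar\mu$.
Three of these can agree only if $\mu=0$. Hence $X=0$, a contradiction. \hfill$\square$

\section{An example in closed form}

When the CR structure is Levi flat, the system can be solved by a quadrature.
Take $\kappa=0$, $F=1$ and $M=\mathbb{C}\times\mathbb{R}$, with $z$ complex and $w$ real, and put
\begin{equation*}
 Z=(\rmi w,\rmi z,1,0),\qquad A=\eps\,(B-B^*)\,\rmd w,\qquad B=\int_0^zN_Z\,\rmd z .
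\end{equation*}
Equations (\ref{TN1}) and (\ref{TN2}) are immediate.
Equation (\ref{TN3}) holds because $A\wedge A=0$ and $B$ is holomorphic in $z$.
Carrying out the integration, we find $b=0$ and
\begin{equation*}
 a=\eps\begin{pmatrix}\frac12wz^2&-w^2z\\[2pt] \frac13z^3&-\frac12wz^2\end{pmatrix}\rmd w,\qquad
 c=\eps\begin{pmatrix}-\re(z^2)&wz\\ w\bar z&0\end{pmatrix}\rmd w,\qquad
 y=\begin{pmatrix}w&\bar z\\z&r\end{pmatrix}.
\end{equation*}
Substitution in (\ref{metric}) gives $\Omega=wr-|z|^2$ and
\begin{equation*}
 \theta_{00}=\rmd w,\qquad \theta_{10}=\rmd z+\tfrac{\eps}{3}wz^3\,\rmd w,\qquad
 \theta_{11}=\rmd r+\eps\left(wr-\tfrac13|z|^2\right)\re(z^2)\,\rmd w .
\end{equation*}
This is the metric (\ref{explicit}). Here $\theta$ is a coframe everywhere, $\chi=1$ and $\lambda=\rmd w$.

Apart from the twist, the proof of Theorem 3 used only Theorem 1 and properties (i)--(iii) of Theorem 2, all of which hold in this example.
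So for small $\eps\neq0$, (\ref{explicit}) is a type N vacuum on $\{-\delta<\tau<-|x|\}$ with properties (b), (c) and (d).

Its rays are expanding and twist-free, so locally it belongs to the known Robinson--Trautman family \cite{Exact}.
What appears to be new is its global interpretation.
Each wave front $w=\mathrm{const}$ meets $\mathcal M$ in a region where $z$ is bounded, and the singular line at $z=\infty$ never enters the spacetime.
The review \cite{Bicak} names the boost-rotation symmetric metrics as the only explicit radiative solutions whose null infinity has smooth spherical cross-sections.
The metric (\ref{explicit}) is a further example.

\section{Conclusions}

We have written the type N Einstein equations as the system (\ref{TN1}--\ref{TN3}) on the CR manifold of rays,
and have solved it near the ray through timelike infinity.
The resulting metrics are
\begin{equation*}
 \mathbf g=-\frac{\det\left(\rmd y-\kappa c^\#+ay+ya^\dagger+ycy\right)}{(\det y-\kappa)^2},\qquad \Lambda=12\kappa .
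\end{equation*}
Here $y$ is given by (\ref{ray}), while $Z$, $a$ and $c$ are the convergent power series determined by (\ref{CK}) and (\ref{data}) from the two holomorphic functions $F$ and $G$.
For $\Lambda=0$ they describe pure gravitational radiation of finite positive energy, which is regular on a complete hyperboloid and disperses without forming a singularity.
Thus being of type N forces neither singular lines nor future incompleteness on an asymptotically flat vacuum field, whether or not its rays twist.

The result is one-sided in time, and the theorems of \cite{Mason,CT} indicate that it has to be.
Reversing time gives past complete solutions, but we do not claim completeness in both directions.
Nor do we settle the conjecture discussed in \cite{CT} for congruences that are not transverse to null infinity.
Our initial slices are hyperboloidal, and we have not shown that these spacetimes occur as the late-time part of a development of asymptotically Euclidean data.
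Finally, our twisting metrics are given by convergent series, so the problem of finding a second twisting type N vacuum in closed form remains open.

\appendix
\section{Algebraic identities}

The adjoint of a block matrix is
\begin{equation*}
 \begin{pmatrix}X_{11}&X_{12}\\X_{21}&X_{22}\end{pmatrix}^{\!*}
 =\begin{pmatrix}X_{22}^\dagger&X_{12}^\dagger\\X_{21}^\dagger&X_{11}^\dagger\end{pmatrix}.
\end{equation*}
So $A^*=-A$ means that $A$ has the block form in (\ref{blocks}), with $b$ and $c$ Hermitian.
Such a matrix annihilates the form $k_1\det(\omega,\omega')+k_2\det(\pi,\pi')$, where $k_1,k_2$ are real and not both zero, exactly when
\begin{equation*}
 \tr a=0,\qquad k_1b^\#+k_2c=0 .
\end{equation*}
The choice $(k_1,k_2)=(1,\kappa)$ gives (\ref{blocks}), and $(k_1,k_2)=(-\kappa,-1)$ gives the shape of (\ref{Aprime}).

The matrix $N_Z$ annihilates $I$, because
\begin{equation*}
 I(N_Zv,v')+I(v,N_Zv')=I(Z,v)I(Z,v')+I(Z,v')I(v,Z)=0 .
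\end{equation*}
For its adjoint, put $Z^\flat=(\kappa J\bar\pi,J\bar\omega)$. Since $J^2=-1$, we have
\begin{equation*}
 \langle Z^\flat,v\rangle=I(Z,v),\qquad I(Z^\flat,v)=-\kappa\langle Z,v\rangle .
\end{equation*}
The first identity gives $N_Z^*v=\langle Z,v\rangle Z^\flat$. The second then gives
\begin{equation*}
 I(N_Z^*v,v')+I(v,N_Z^*v')=-\kappa\langle Z,v\rangle\langle Z,v'\rangle+\kappa\langle Z,v'\rangle\langle Z,v\rangle=0 .
\end{equation*}
So $fN_Z-\bar fN_Z^*$ annihilates $I$. It is also skew-adjoint, and hence lies in $\mathfrak g$.
The same formulas show that $N_ZZ=0$, and that $N_Z^*Z=0$ when $Z$ is null.

For the frame (\ref{frame}), the identity $S^*S=1$ follows from $yy^\#=\det y$.
For $v=(\omega,\pi)$ and $v'=(\omega',\pi')$ we have
\begin{equation*}
 \Omega\,I(Sv,Sv')=\det(-\kappa\omega+\rmi y\pi,\,-\kappa\omega'+\rmi y\pi')
 +\kappa\det(\rmi y^\#\omega+\pi,\,\rmi y^\#\omega'+\pi').
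\end{equation*}
The mixed terms cancel, because $\det(y\xi,\eta)=\det(\xi,y^\#\eta)$. What remains is
\begin{equation*}
 (\kappa^2-\kappa\det y)\det(\omega,\omega')+(\kappa-\det y)\det(\pi,\pi')=\Omega\,I'(v,v').
\end{equation*}

\end{document}
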